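\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\title{Equidistribution of lines over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a set of lines in $\FF_p^n$ samples every subset of $\FF_p^n$ in the correct proportion, and in particular covers $(1-o(1))p^n$ points, unless the lines cluster in subvarieties of bounded degree or lift to a branched cover of bounded degree. The theorem applies once the number of lines is a large multiple of $p^{n-1}$. This is optimal; the spectral method needs $p^{2n-3}$ lines. In three dimensions the only obstructions are planes and the tangent lines of a smooth quadric, such as the projections of the lines in the group $SL_2$. The proof shows that any algebraic constraint on the directions of the lines through typical points comes from a global constraint of bounded degree, and then compares Hilbert functions in degrees larger than the characteristic.
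\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $L$ be a set of lines in $\FF_p^n$. A Kakeya estimate bounds the size of the union of these lines from below. We study a finer property. For $0<\eps<1$, say that $L$ is \emph{$\eps$-equidistributed} if for every set $A\subset\FF_p^n$, all but at most $\eps\#L$ of the lines $\ell\in L$ satisfy
\begin{equation}\label{equi}
\Big|\frac{\#(\ell\cap A)}{p}-\frac{\#A}{p^n}\Big|\leq\eps .
\end{equation}
Taking $A$ to be the complement of the union, we see that such a family covers at least $(1-\eps)p^n$ points. It must therefore have about $p^{n-1}$ lines or more. In the other direction, a second moment computation shows that every family with at least $\eps^{-3}np^{2n-3}$ lines is $\eps$-equidistributed. Our main result identifies the obstructions in the whole range between these two sizes. Below, $\kk$ is the algebraic closure of $\FF_p$, and varieties and polynomials have coefficients in $\kk$.

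\begin{thm}\label{mainThm}
For all $n\geq2$ and $0<\eps<1$ there is a number $C$ with the following property. Let $p$ be a prime and let $L$ be a non-empty set of lines in $\FF_p^n$. Suppose that
\begin{itemize}
\item[(W)] every irreducible variety $V\subsetneq\Aff^n$ of degree at most $C$ contains at most $C^{-1}p^{\dim V-n}\#L$ lines of $L$;
\item[(S)] if $F(z_1,\ldots,z_n,s)$ is an irreducible polynomial of degree at most $C$, and of degree at least $2$ in $s$, then the equation $F(a+tv,s)=0$ has a solution $s\in\kk(t)$ for at most $C^{-1}\#L$ of the lines $\{a+tv\}$ in $L$.
\end{itemize}
Then $L$ is $\eps$-equidistributed.
\end{thm}

Condition (W) is a form of the polynomial Wolff axioms. Condition (S) says that no irrational algebraic function of bounded degree becomes rational along many of the lines. In three dimensions both conditions can be made explicit.

\begin{thm}\label{threeThm}
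For all $0<\eps<1$ there is a number $C$ with the following property. Let $L$ be a set of at least $Cp^2$ lines in $\FF_p^3$. Suppose that each plane contains at most $C^{-1}p^{-1}\#L$ of the lines, and that each smooth quadric surface in $\PP^3$ contains or is tangent to at most $C^{-1}\#L$ of the lines. Then $L$ is $\eps$-equidistributed.
\end{thm}

\noindent{\bf Remarks}.\\
1. Applied to a single line, (W) says that $\#L\geq Cp^{n-1}$. Conversely, suppose that each variety of dimension $k<n$ and degree at most $C$ contains at most $Kp^{k-1}$ lines of $L$. Then (W) holds as soon as $\#L\geq CKp^{n-1}$.

\medskip

\noindent 2. Condition (S) is a condition on tangency. For large $p$, the preimage of a line that is transversal to the branch divisor of a normal cover of $\PP^n$ of bounded degree is smooth and connected \cite{FL}, so it has no section. Thus (S) holds if few lines of $L$ fail to be transversal to any one hypersurface of bounded degree. In particular it holds if $L$ is not concentrated in a hypersurface of bounded degree in the Grassmannian. We do not use this remark below.

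\medskip

\noindent 3. The proof uses compactness and gives no explicit value of $C$. It is also specific to prime fields: Lemma \ref{kakeyaLem} below fails over $\FF_{p^2}$ because of the Heisenberg example. We prove no new Euclidean estimate.

\subsection{Two appearances of $SL_2$}
Katz, Wu, and Zahl \cite{KWZ}, and independently F\"assler and Orponen \cite{FO}, proved the Kakeya conjecture for the lines $(a,b,0)+\operatorname{span}(c,d,1)$ in $\mathbb R^3$ with $ad-bc=1$. These lines were suggested by the $SL_2$ near miss of \cite{KZ}, and they are a model for plany Kakeya sets. A remark in \cite{KWZ} raises the possibility that the same estimate holds for every family of lines that enforces the Wolff axioms.

Over $\FF_p$, a plane contains $O(p)$ of these lines and a smooth quadric is tangent to $O(p^2)$ of them. Hence any $Cp^2$ of them are equidistributed. For this one family the conclusion also follows from the spectrum of the symplectic generalized quadrangle. The content of Theorem \ref{mainThm} is that no algebraic description of $L$ has to be given in advance.

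The lines \emph{contained in} $SL_2$ behave differently. For odd $p$, write its elements as
\[
\begin{pmatrix}w+z_1&z_2\\ z_3&w-z_1\end{pmatrix},\qquad w^2=Q(z):=1+z_1^2+z_2z_3 .
\]
The cosets of the unipotent subgroups of order $p$ are lines. Forgetting $w$, we obtain about $p^3/2$ lines in $\FF_p^3$, with $O(p)$ in any plane. They satisfy (W) for large $p$. But $Q$ takes square values on each of them, so they miss about half of $\FF_p^3$. Hence (S) cannot be dropped. Tangent lines of quadrics were used in this way by Tao \cite{TaoNik}. Theorem \ref{threeThm} says that apart from planes, smooth quadrics are the only obstruction in three dimensions.

\subsection{Earlier work}
Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\mathbb R^3$. The maximal conjecture in $\mathbb R^3$ and the set conjecture in $\mathbb R^4$ have been announced in \cite{OAI}. The polynomial Wolff axioms were introduced by Guth and Zahl \cite{GZ}; see also the survey \cite{Z}.

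Over finite fields, Dvir's method \cite{D} and its refinements with multiplicities \cite{DKSS,BC} show that lines in all directions cover a positive proportion of the space. Ellenberg and Hablicsek \cite{EH} and Koll\'ar \cite{K} obtained a positive proportion in $\FF_p^3$ under the Wolff axioms, adapting the method of Guth and Katz. Walsh \cite{W} proved incidence bounds in all dimensions in terms of concentration on varieties of arbitrary degree. These results lose a constant factor, and so they cannot distinguish the two $SL_2$ families above. We need a bound of this kind as a tool, and prove it as Lemma \ref{kakeyaLem}.

The question of when a union of lines has density $1-o(1)$ was raised by Lund, Saraf, and Wolf \cite{LSW} in connection with Nikodym sets. They conjectured that in $\FF_q^3$ it suffices to have substantially more than $q^{5/2}$ lines, not concentrated in planes. The quadric example shows that a further hypothesis is needed. Theorem \ref{threeThm} proves the corrected statement over prime fields, with the optimal exponent $2$ in place of $5/2$. Chao and Yu \cite{CY} treated Nikodym sets whose lines satisfy an algebraic spreadness assumption at each point. Proposition \ref{spreadProp} below derives a relative version of such an assumption from (W).

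\subsection{A sketch of the proof}
Suppose that a bounded function $f$ of mean zero has average greater than $\eps$ on every line of $L$. Let $Y$ be a smallest algebraic family of bounded degree that contains a positive proportion of $L$. The set $L$ may be very sparse in $Y(\FF_p)$. The full family $Y(\FF_p)$ is equidistributed, by (W), (S), and the Lang--Weil estimate. We must transfer this property to $L$.

\subsubsection{From local to global constraints}
The lines of $Y$ through a point $y$ form a cone. We show that at a typical point, the directions of $L$ are Zariski dense in this cone. If not, they lie in smaller cones, which a priori depend on $y$ in an arbitrary way. We regard these cones, and the lines of $L$, as varieties of bounded degree in the space of pairs (point, direction). A lemma from differential algebra shows that varieties which are linked by many intersections lie in a common variety of bounded degree. This gives an algebraic family smaller than $Y$. The step is a robust version of the fact, noted in \cite{KWZ}, that a field of planes swept out by lines is either integrable or projectively equivalent to the $SL_2$ field.

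\subsubsection{Counting polynomials}
Consider the polynomials of degree about $mp$, modulo those that vanish on $L$. By the previous step and the equidistribution of $Y(\FF_p)$, this space sees all jets of order $m$ along the cones, at almost every point of $\FF_p^n$. That gives a lower bound for its dimension. On the other hand, a polynomial that vanishes along the cone at each $y$ to order $m(1+\gamma(f(y)-\eps/2))$ has too many zeros on the lines of $L$. That gives an upper bound which is smaller, because $f$ has mean zero.

\subsubsection{Sources}
Lemma \ref{orbitLem} adapts the multiplicity argument that bounds the degree of a Fano manifold using chains of rational curves \cite{KMM}. The use of jets to detect special varieties goes back to the flecnode polynomial; see \cite{GZ2}. Auxiliary polynomials in a point and a direction appear in the recent work of Lewko \cite{Le} and of Miao and Xie \cite{MX}. Proposition \ref{mixProp} is in the spirit of Tao's algebraic regularity lemma \cite{TaoReg}. The final count is a weighted form of the method of \cite{DKSS,BC,CY}. We also recall a 2026 announcement of a power-saving bound for Nikodym sets, which we believe uses a similar comparison of Hilbert functions. We cannot give a reference for it, and we claim nothing new about Nikodym sets.

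\section{Geometric lemmas}\label{geomSec}

A polynomial \emph{vanishes on} a variety if it does so identically. The degree of an algebraic set is the sum of the degrees of its components. Besides B\'ezout's inequality, we use three standard facts about an irreducible variety $X$ of dimension $j$.
\begin{itemize}
\item Polynomials of degree at most $e$ span a space of dimension at most $\deg X\binom{e+j}{j}$ on $X$ \cite{Ch}.
\item $X$ has at most $(\deg X)p^j$ points with coordinates in $\FF_p$.
\item If $X$ is defined over $\FF_p$, then it has $(1+O(p^{-1/2}))p^j$ such points. The constant depends only on $\deg X$ and the ambient dimension \cite{LW}.
\end{itemize}
We also use ultraproducts. Given primes tending to infinity and a non-principal ultrafilter, the ultraproduct $\bk$ of the fields $\kk$ is algebraically closed of characteristic zero. Varieties and maps over $\bk$ correspond to sequences of varieties and maps of bounded degree. This correspondence preserves dimension, irreducibility, and all first-order properties \cite{vdDS}.

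\subsection{Chains of curves}
Let $F$ be a field of characteristic zero with commuting derivations $\partial_1,\ldots,\partial_k$. Let $z=(x,y)\in F^k\times F^{N-k}$, and suppose that $(\partial_ix_j)$ is the identity matrix. A \emph{curve} is a field containing $F$, together with a derivation $\delta$ of that field, such that
\[
\delta g=\sum_i(\delta x_i)\,\partial_ig\quad\textrm{for all}\ g\in F,
\]
and such that $z$ has transcendence degree at most $1$ over $\ker\delta$.

\begin{lem}\label{orbitLem}
Fix a set of curves, and let $F_0$ be the subfield of $F$ on which all of their derivations vanish. Then $z$ has transcendence degree at most $k$ over $F_0$.
\end{lem}

\begin{proof}
{\bf Step 1: A common field.} Let $\UU\supset F$ be an algebraically closed field into which all the curves embed over $F$. Extend the $\partial_i$ to commuting derivations of $\UU$ by sending a transcendence basis of $\UU/F$ to zero. Let $\Lambda\subset\UU^k$ be the span of the vectors $\delta x$, over all the curves and all such embeddings. This space is invariant under $\operatorname{Aut}(\UU/F)$, so it has a basis in $F^k$. The field $F_0$ consists of those $g\in F$ with $(w\cdot\partial)g=0$ for all $w\in\Lambda$. Choose embedded curves $\delta_1,\ldots,\delta_r$ whose vectors $\delta_lx$ span $\Lambda$.

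Let $d\geq1$, and let $\bm$ be the vector of all monomials in $z$ of degree at most $d$. Let $U_j$ be the $\UU$-span of the vectors $\partial^\alpha\bm$ with $|\alpha|\leq j$. Thus $\dim U_j\leq\binom{j+k}{k}$. The integers $A$ and $s$ below will not depend on $d$.

\medskip

\noindent{\bf Step 2: Moving along one curve.} Let $\delta$ be one of $\delta_1,\ldots,\delta_r$. Define
\[
\xi=\sum_{j\geq1}\frac{t^j}{j!}\,\delta^jx,\qquad
\theta(g)=\sum_\alpha\frac{\xi^\alpha}{\alpha!}\,\partial^\alpha g .
\]
Then $\theta\colon\UU\to\UU[[t]]$ is a ring homomorphism, and $\theta(g)=g+t(\delta x\cdot\partial)g+\cdots$. On $F$ it agrees with $e^{t\delta}$. Indeed, both maps are the identity at $t=0$, and both satisfy $\frac{d}{dt}\theta(g)=\sum_i\frac{d\xi_i}{dt}\theta(\partial_ig)$, which determines the coefficients recursively. We claim that
\begin{equation}\label{oneCurve}
\theta(U_j)\subset U_{j+Ad}[[t]].
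\end{equation}

Since $z$ has transcendence degree at most $1$ over $\ker\delta$, the entries of $\bm$ span a space of dimension at most $Ad$ over $\ker\delta$, for some $A$. Hence the vectors $\bm,\delta\bm,\delta^2\bm,\ldots$ span a space of dimension at most $Ad$. Once one of them lies in the span of its predecessors, so do all later ones. The first $Ad$ of them therefore span the rest. Now $\delta^i\bm/i!$ is the coefficient of $t^i$ in $\theta(\bm)$, and so it lies in $U_i$. We conclude that $\theta(\bm)\in U_{Ad}[[t]]$.

Applying $\partial_j$ to the coefficients of $\theta(g)$ gives
\[
\partial_j\theta(g)=\theta(\partial_jg)+\sum_i(\partial_j\xi_i)\,\theta(\partial_ig).
\]
Since $t$ divides $\xi$, this system can be solved. Each $\theta(\partial_ig)$ is a combination of the series $\partial_j\theta(g)$, with coefficients in $\UU[[t]]$ that do not depend on $g$. By induction, $\theta(\partial^\alpha\bm)\in U_{Ad+|\alpha|}[[t]]$. This proves \eqref{oneCurve}. We take the same $A$ for all $r$ curves.

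\medskip

\noindent{\bf Step 3: Moving along chains.} Let $\theta_l$ be the homomorphism attached to $\delta_l$. Put $\Theta_0=\operatorname{id}$ and $\Theta_{s+1}=\theta_1\circ\cdots\circ\theta_r\circ\Theta_s$, where each $\theta_l$ acts on coefficients and introduces a new variable. Let $W(s)$ be the span of the coefficients of $\Theta_s(\bm)$. By \eqref{oneCurve}, $W(s)\subset U_{rsAd}$.

Let $\mathfrak a_s$ be the ideal of polynomials $G$ over $\UU$ with $G(\Theta_sz)=0$. Its part of degree at most $d$ is the annihilator of $W(s)$. The ideals $\mathfrak a_s$ are prime. They decrease with $s$, as we see by setting the new variables to zero. Hence $\mathfrak a_s=\mathfrak a_{s+1}$ for some $s$, and then $W(s)=W(s+1)$ for every $d$.

If $u$ is a coefficient of $\Theta_s(\bm)$, then $(\delta_lx\cdot\partial)u$ is a coefficient of $\Theta_{s+1}(\bm)$. So $W(s)$ is stable under $w\cdot\partial$ for all $w\in\Lambda$.

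\medskip

\noindent{\bf Step 4: Descent to $F_0$.} Let $W$ be the space of vectors in $W(s)$ with entries in $F$. It contains $\bm$, it is stable under $w\cdot\partial$ for $w\in\Lambda\cap F^k$, and its dimension over $F$ is $O(d^k)$. Take its basis in reduced row echelon form. Applying $w\cdot\partial$ to a basis vector gives a vector of $W$ that vanishes in all pivot positions, and hence is zero. So the basis has entries in $F_0$.

Expanding $\bm$ in this basis shows that the monomials in $z$ of degree at most $d$ span a space of dimension $O(d^k)$ over $F_0$. The lemma follows.
\end{proof}

\subsection{Charts and separations}
We now work in $\Aff^N$ over $\kk$. Give each coordinate a real weight, at least $1$, and let $\Vert G\Vert$ be the weighted degree of a polynomial $G$.

\begin{defn}
A \emph{chart} of dimension $k$ and size $D$ consists of a division of the coordinates into $k$ free coordinates $x$ and $c=N-k$ dependent coordinates $y$, and of polynomials $f_1,\ldots,f_c$. We require that all the weights and all the numbers $\Vert f_j\Vert$ are at most $D$. Put $J=\det(\partial f/\partial y)$, with $J=1$ if $c=0$. An irreducible variety \emph{lies in the chart} if $f_1,\ldots,f_c$ vanish on it and $J$ does not.
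\end{defn}

A chart determines commuting derivations $\partial_1,\ldots,\partial_k$ of $\kk[x,y,J^{-1}]$, by the rules that $(\partial_ix_j)$ is the identity and $\partial_if_j=0$. If $X$ lies in the chart, then on $X$ we have
\begin{equation}\label{chainRule}
dg=\sum_i(\partial_ig)\,dx_i .
\end{equation}
Suppose that a polynomial $G$ vanishes on $X$ and $\partial_iG$ does not. Adjoining $G$ to the chart and making $x_i$ dependent gives a chart of dimension $k-1$ with Jacobian $\pm J\partial_iG$. Thus $X$ lies in this new chart.

Let $\cJ$ be the polynomial ring over $\mathbb Z$ in the variables $x_i$ and $y_{j,\alpha}$, where $\alpha\in\mathbb N^k$. It has the evident derivations $\partial_i$. In a chart we substitute $\partial^\alpha y_j$ for $y_{j,\alpha}$. Each $g\in\cJ$ then becomes a quotient $G/J^a$ with $a=O_g(1)$ and $\Vert G\Vert=O_g(D)$. We call $G$ the \emph{numerator} of $g$.

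\begin{lem}\label{dichotomyLem}
Given $N,k,m$, there are a finite set $\cJ_0\subset\cJ$ and a number $M$ with the following property. Let $p>M$, and let $\cX$ be a non-empty family of irreducible varieties of degree at most $m$ that lie in a chart of dimension $k$. Suppose that each element of $\cJ_0$ vanishes on all members of $\cX$ or on none. Call a quotient $a/b$ with $a,b\in\cJ_0$ \emph{invariant} if on every member we have $b\neq0$ and $d(a/b)=0$. Then one of the following holds.
\begin{itemize}
\item[(A)] There are an invariant quotient $\psi$ and an index $i$ such that $\partial_i\psi$ vanishes on no member.
\item[(B)] For each $j\leq c$ there is a polynomial $\Phi_j(x,y_j)$ of degree at most $M$, whose coefficients are invariant quotients, such that on every member $\Phi_j=0$ and $\partial\Phi_j/\partial y_j\neq0$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose not. Take counterexamples $\cX_\nu$ in which the sets $\cJ_0$ increase to $\cJ$ and $M\to\infty$, and fix a non-principal ultrafilter. Let $\mathfrak p$ be the set of $g\in\cJ$ that vanish on the members of $\cX_\nu$ for almost all $\nu$. For any choice of $X_\nu\in\cX_\nu$, this is the kernel of the map from $\cJ$ to the ultraproduct $K$ of the fields $\kk(X_\nu)$. Hence $\mathfrak p$ is prime, and the fraction field $F$ of $\cJ/\mathfrak p$ has characteristic zero. If $g\in\mathfrak p$ and $\partial_ig\notin\mathfrak p$, then $g/1$ satisfies (A) for almost all $\nu$. So the $\partial_i$ descend to $F$.

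For each member $X$, choose a transcendence basis $t_1,\ldots,t_j$ of $\kk(X)$ among the coordinates. Every other coordinate satisfies an equation of degree at most $m<p$ over $\kk[t_1,\ldots,t_j]$. Thus the derivations $\partial/\partial t_a$ extend to $\kk(X)$, and their common kernel is the kernel of $d$.

Choose $X_\nu\in\cX_\nu$ and one of these derivations for each $\nu$; if $X_\nu$ is a point, take the zero derivation. We obtain a derivation $\delta$ of $K\supset F$. It is a curve in the sense of Lemma \ref{orbitLem}, by \eqref{chainRule} and because the equations of degree at most $m$ persist in $K$. Let $F_0$ be the subfield of $F$ killed by all curves of this form.

An element of $F_0$ is an invariant quotient for almost all $\nu$, since otherwise we could choose a curve that does not kill it. As (A) fails, every $\partial_i$ vanishes on $F_0$. It follows that $x_1,\ldots,x_k$ are algebraically independent over $F_0$. By Lemma \ref{orbitLem}, each $y_j$ is algebraic over $F_0(x)$. Its minimal polynomial, with denominators cleared, satisfies (B) for almost all $\nu$. This is a contradiction.
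\end{proof}

\begin{defn}
A \emph{separation} of size $D$ of a family $\cX$ is a partition of $\cX$ into groups, together with a polynomial $h_X$ for each $X\in\cX$. We require that $\Vert h_X\Vert\leq D$, that $h_X$ does not vanish on $X$, and that $X\setminus Z(h_X)$ and $X'\setminus Z(h_{X'})$ are disjoint whenever $X$ and $X'$ are in different groups.
\end{defn}

If each group of a separation is separated further, then multiplying the polynomials gives a separation of $\cX$. The sizes add.

\begin{prop}\label{sepProp}
Given $N$ and $m$, there is a number $C$ with the following property. Let $\cX$ be a finite family of irreducible varieties of degree at most $m$ that lie in a chart of dimension $k$ and size $D\leq p/C$.
\begin{itemize}
\item[(i)] $\cX$ has a separation of size $CD$ in which each group lies in a chart of size $CD$ and of some dimension $k'\leq k$, and is contained in an algebraic set of dimension at most $k'$ and degree at most $C$.
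\item[(ii)] Suppose that a non-zero polynomial $G(x)$ in the free coordinates, with $\Vert G\Vert\leq D$, vanishes on all members. Then $\cX$ has a separation of size $D$ in which each group lies in a chart of dimension $k-1$ and size $D$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We use induction on $k$. Let $h_X$ be the product of $J$ and of those numerators of elements of $\cJ_0$ that do not vanish on $X$. Grouping the members according to which numerators vanish on them gives a separation of size $O(D)$. Apply Lemma \ref{dichotomyLem} to each group.

An invariant quotient $\psi$ is constant on each member $X$. Indeed, $d\psi=0$ means that $\psi$ is a $p$-th power in $\kk(X)$. If it were not constant, its polar divisor on the normalized projective closure of $X$ would have degree at least $p$. But this degree is $O(mD)$, which is less than $p$ if $C$ is large.

Divide each group further according to the values of all its invariant quotients. This is still a separation with the same polynomials $h_X$, since these values can be read off at any point of $X\setminus Z(h_X)$.

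In case (B), the polynomials $\Phi_j$ now have constant coefficients on each new group. That group is contained in the closure of the set where every $\Phi_j$ is zero and no $\partial\Phi_j/\partial y_j$ is zero. This closure has dimension at most $k$ and degree at most $M^c$.

In case (A), which cannot occur when $k=0$, write $\psi=a/b$ and let $\lambda$ be its value on a new group. Clearing powers of $J$ from $a-\lambda b$ gives a polynomial $G$ with $\Vert G\Vert=O(D)$. It vanishes on every member of the group, and $\partial_iG$ vanishes on none. So the group lies in a chart of dimension $k-1$ and size $O(D)$, and we apply the induction hypothesis.

(ii) Order the multi-indices so that $|\alpha|$ is non-decreasing. Let $\alpha(X)$ be the first $\alpha$ for which $\partial^\alpha G$ does not vanish on $X$. It exists because $\deg G<p$, and it is not zero. Group the members by $\alpha(X)$ and take $h_X=\partial^{\alpha(X)}G$. This is a separation. For the group with index $\alpha$, choose $i$ with $\alpha_i>0$ and adjoin $\partial^{\alpha-e_i}G$ to the chart.
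\end{proof}

\subsection{A Kakeya estimate with a constant loss}

\begin{lem}\label{kakeyaLem}
For each $n$ there is a number $C_0$ with the following property. Let $C_0\leq R\leq p$, let $E\subset\FF_p^n$, and let $L$ be a set of lines that each contain at least $R$ points of $E$. Then there is a set $\mathcal V$ of irreducible varieties of degree at most $C_0$ such that each line of $L$ lies in one of them, and
\[
\sum_{V\in\mathcal V}R^{\dim V}\leq C_0\#E .
\]
\end{lem}

\begin{proof}
Give all coordinates weight $1$. We find an increasing sequence of constants $B_k\geq1$ so that the conclusion holds, with constant $B_k$, whenever $L$ lies in a chart of dimension $k$ and size $D\leq R/B_k$. The lemma is the case $k=n$, $D=1$. No line lies in a chart of dimension $0$, so let $k\geq1$. Put $D'=\lfloor R/(4B_{k-1})\rfloor$, and take $B_k$ so large that $CD\leq D'$, where $C$ is the constant of Proposition \ref{sepProp}.

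Apply part (i) of that proposition. For the $i$-th group, let $E_i$ be the union of the sets $(E\cap\ell)\setminus Z(h_\ell)$ over its lines. The sets $E_i$ are disjoint, and each line has at least $R/2$ points in its own $E_i$. Let $k'$ be the dimension of the chart of this group.

If $\#E_i\geq(D')^{k'}/k'!$, we cover the group by the components of the algebraic set given by (i). Their contribution to the sum is $O(R^{k'})=O(\#E_i)$. Otherwise some non-zero polynomial of degree at most $D'$ in the free coordinates vanishes on $E_i$, and hence on all the lines of the group. By (ii), the group separates into subgroups that lie in charts of dimension $k'-1$ and size $D'$. As before, these subgroups have disjoint sets of points in $E_i$, and each line keeps at least $R/4$ points. Apply the induction hypothesis to each subgroup and sum.
\end{proof}

\section{The algebraic family of a counterexample}\label{familySec}

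Suppose that Theorem \ref{mainThm} fails for some $n$ and $\eps$. Take a sequence of counterexamples with $C\to\infty$. Since $\#L\geq Cp^{n-1}$, we have $p\to\infty$. Fix a non-principal ultrafilter and suppress the index. From now on, ``bounded'', $O(\cdot)$, $o(\cdot)$ and ``positive proportion'' refer to this ultrafilter, and we identify varieties of bounded degree with varieties over $\bk$.

We pass to a positive proportion of $L$ and permute the coordinates. We may then suppose that each line has the form $\ell=\{(a+tv_\ell,t)\}$ with $(a,v_\ell)\in\FF_p^{2n-2}$, and that there is a function $f\colon\FF_p^n\to[-1,1]$ of mean zero with
\begin{equation}\label{biased}
\frac1p\sum_{y\in\ell}f(y)>\eps\quad\textrm{for all}\ \ell\in L .
\end{equation}
Conditions (W) and (S) continue to hold for every fixed bound on the degree, with $o(1)$ in place of $C^{-1}$. We use (W) mainly in the following form.

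\begin{lem}\label{noSplitLem}
Fix $0<\eta\leq1$. Suppose that a subset of $L$ is partitioned into groups $L_i$, and that $E_i\subset\FF_p^n$ are sets with $\sum_i\#E_i=O(p^n)$. Suppose that each line of $L_i$ contains at least $\eta p$ points of $E_i$. Then the groups with $\#E_i<C_0^{-1}\eta^np^n$ contain $o(\#L)$ lines in total.
\end{lem}

\begin{proof}
Apply Lemma \ref{kakeyaLem} to each such group with $R=\eta p$. None of the resulting varieties is $\Aff^n$, and together they satisfy $\sum_Vp^{\dim V}=O(p^n)$. Now sum the bound (W) over these varieties.
\end{proof}

Let $Y\subset\Aff^{2n-2}$ be an irreducible variety of bounded degree that contains a positive proportion of $L$, and has the least possible dimension. Replace $L$ by $L\cap Y$. Then
\begin{equation}\label{generic}
\textrm{each proper closed subset of $Y$ of bounded degree contains $o(\#L)$ lines.}
\end{equation}
Applying this to the intersection of $Y$ with its Frobenius conjugate shows that $Y$ is defined over $\FF_p$. Since $\#L/p^{n-1}\to\infty$, we have $\dim Y\geq n$. Define $k\geq2$ by
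\[
\dim Y=n+k-2 .
\]

Let $I\subset\Aff^n\times\Aff^{n-1}$ be the set of pairs $(z,v)$ for which the line through $z$ with direction $(v,1)$ belongs to $Y$. Thus $I\cong Y\times\Aff^1$. By (W), the projection $I\to\Aff^n$ is dominant. Write $C_z\subset\Aff^{n-1}$ for its fiber over $z$. Let $\Omega$ be the algebraic closure of $\bk(Y)$. Restricting to the generic line of $Y$ gives inclusions
\[
\bk(z)\subset\bk(I)=\bk(Y)(t)\subset\Omega(t).
\]

\begin{lem}\label{fieldLem}
{\rm(i)} A function in $\bk(z)$ that is constant along the generic line of $Y$ lies in $\bk$.

{\rm(ii)} The field $\bk(z)$ is algebraically closed in $\Omega(t)$.
\end{lem}

\begin{proof}
(i) Suppose that $A/B\notin\bk$ is constant along the generic line. By \eqref{generic}, all but $o(\#L)$ lines are not contained in $Z(B)$. Group these lines by the value $\lambda$ that $A/B$ takes on them. The sets $E_\lambda=\{y\in\FF_p^n\colon B(y)\neq0,\ A(y)=\lambda B(y)\}$ are disjoint and have size $O(p^{n-1})$. This contradicts Lemma \ref{noSplitLem}.

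(ii) Suppose that $s\in\Omega(t)\setminus\bk(z)$ is algebraic over $\bk(z)$, and let $F(z,s)=0$ be its irreducible equation. The coefficients of $s$ lie in a finite extension of $\bk(Y)$. Specializing them shows that $F$ has a rational solution of bounded degree along every line in a dense open subset of $Y$. By \eqref{generic}, this contradicts (S).
\end{proof}

Part (ii) is the only place where (S) is used. It implies that the generic fiber of $I\to\Aff^n$ is geometrically irreducible. Choose a dense open set $O\subset\Aff^n$, of bounded complexity and defined over $\FF_p$, over which $I$ is flat and each $C_z$ is irreducible of dimension $k-1$.

\begin{prop}\label{mixProp}
If $g\colon\FF_p^n\to[-1,1]$ has mean zero, then
\[
\sum_{\ell\in Y(\FF_p)}\Big|\frac1p\sum_{y\in\ell}g(y)\Big|^2=o(p^{n+k-2}).
\]
\end{prop}

\begin{proof}
Let $W_r$ be the variety of chains $(z_0,\ell_1,z_1,\ldots,\ell_r,z_r)$, where $z_i\in O$, $\ell_i\in Y$, and $\ell_i$ contains $z_{i-1}$ and $z_i$. Let $W_r(z_0)$ be the variety of chains that start at $z_0$. Each map $W_r\to W_{r-1}$ is flat, with irreducible fibers of dimension $k$. Hence $W_r$ and $W_r(z_0)$ are irreducible, and $\dim W_r=n+rk$.

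\medskip

\noindent{\bf Step 1: Chains reach the generic point.} For generic $z_0$, let $V_r(z_0)$ be the closure of the set of endpoints of $W_r(z_0)$. These irreducible varieties increase with $r$, so $V_r(z_0)=V_{r+1}(z_0)$ for some $r$. If $(z_0,\ell_1,z_1)$ is generic in $W_1$, then $V_r(z_1)\subset V_{r+1}(z_0)$. Comparing dimensions gives $V_r(z_1)=V_r(z_0)$.

The coefficients of the normalized Chow form of $V_r(z_0)$ are therefore rational functions of $z_0$ that are constant along the generic line. By Lemma \ref{fieldLem}(i), $V_r(z_0)$ is defined over $\bk$. It contains the generic point $z_0$, so it is $\Aff^n$. Fix this $r$.

\medskip

\noindent{\bf Step 2: The general fiber of $(z_0,z_{2r})\colon W_{2r}\to O\times O$ is irreducible.} The fiber over $(z_0,b)$ is $W_r(z_0)\times_OW_r(b)$, where the product is taken over the middle point $z_r$. By Step 1, the map $(z_0,z_r,z_{2r})\colon W_{2r}\to O^3$ is dominant. So over a dense open subset of $O\times O$, every component of the fiber dominates the middle copy of $O$, and the number of geometric components is constant. We compute this number with $b\in O(\bk)$ general and $z_0$ generic.

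Let $K_1$ be the function field of $W_r(z_0)$ over the algebraic closure of $\bk(z_0)$, and let $K_2$ be the function field of $W_r(b)$ over $\bk$. The field $K_1$ is contained in $\Omega'(t)$. Here $\Omega'\supset\Omega$ is the algebraic closure of the field of definition of $(z_0,\ell_1,\ldots,\ell_r)$, and $t$ is the last coordinate of $z_r$. Since $\Omega(t)$ is algebraically closed in $\Omega'(t)$, Lemma \ref{fieldLem}(ii) shows that $\bk(z_r)$ is algebraically closed in $K_1$. The characteristic is zero, so $K_1\otimes_{\bk(z_r)}K_2$ is a domain. Thus there is exactly one component.

\medskip

\noindent{\bf Step 3: Counting chains.} Set $g$ equal to zero outside $O$. This changes its mean, and its average on each line that meets $O$, by $O(1/p)$. The other lines of $Y(\FF_p)$ number $O(p^{n+k-3})$.

Let $T$ be the positive semi-definite operator on functions on $O(\FF_p)$ with kernel $p^{-k}\#\{\ell\in Y(\FF_p)\colon y,y'\in\ell\}$. The kernel of $T^{2r}$ is $p^{-2rk}$ times the number of rational chains from $y$ to $y'$. By Step 2 and the Lang--Weil estimate, it equals $(1+O(p^{-1/2}))p^{-n}$ on a dense open subset of $O\times O$. The remaining chains lie in a proper closed subset of $W_{2r}$, so there are $O(p^{n+2rk-1})$ of them. Hence $\langle T^{2r}g,g\rangle=o(p^n)$. By H\"older's inequality for the spectral measure of $g$,
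\[
p^{-k}\sum_{\ell\in Y(\FF_p)}\Big|\sum_{y\in\ell}g(y)\Big|^2
=\langle Tg,g\rangle
\leq\langle T^{2r}g,g\rangle^{\frac1{2r}}\langle g,g\rangle^{1-\frac1{2r}}=o(p^n).\qedhere
\]
\end{proof}

\section{The directions through a typical point}

We keep the notation of Section \ref{familySec}. An \emph{incidence} is a pair $(y,\ell)$ with $\ell\in L$ and $y\in\ell\cap\FF_p^n$. There are $p\#L$ incidences. The next result upgrades the global property \eqref{generic} to a pointwise one.

\begin{prop}\label{spreadProp}
Fix $m$. For each $y\in O(\FF_p)$, let $X_y$ be a proper closed subset of $C_y$ of degree at most $m$. Then the number of incidences with $y\in O$ and $v_\ell\in X_y$ is $o(p\#L)$.
\end{prop}

\begin{proof}
We prove this when all the $X_y$ have dimension at most $j$, by induction on $j\leq k-2$, and for all $m$ at once. The case $j=-1$, in which the sets are empty, is trivial. Suppose that for some fixed $\eta>0$ there are at least $\eta p\#L$ such incidences.

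\medskip

\noindent{\bf Step 1: Passing to the space of pairs.} For $\ell\in L$, let $\tilde\ell=\ell\times\{v_\ell\}\subset I$. Call the irreducible components of the sets $\{y\}\times X_y\subset I$ \emph{vertical varieties}. There are at most $m$ of them over each point $y$.

Choose $k-1$ of the coordinates of $v$, denoted by $u$, so that $(z,u)$ is a transcendence basis of $\bk(I)$. The irreducible equations of the other coordinates form a chart of dimension $n+k-1$, with free coordinates $(z,u)$. The variety $I$ lies in this chart. Let $J$ be its Jacobian.

By \eqref{generic}, we may discard the $o(\#L)$ lines for which $J$ vanishes on $\tilde\ell$. We also discard the vertical varieties on which $J$ vanishes. This costs $O(1)$ incidences on each remaining line. Finally, we keep only those lines for which $\tilde\ell$ meets the vertical varieties in at least $\eta p/2$ points. At least $\eta\#L/3$ lines are kept. Let $\cX$ consist of their lifts $\tilde\ell$ and of the remaining vertical varieties.

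\medskip

\noindent{\bf Step 2: One more equation.} Let $C\geq1$ be the constant of Proposition \ref{sepProp} for $N=2n-1$ and $m$. Put $D=\lfloor\eta p/(24C)\rfloor$. Let $e$ be a large fixed integer. Give the coordinates of $z$ weight $1$, and those of $v$ weight $D/e$. The constant $C$ does not depend on these weights, so we are free to choose $e$ after $C$. If $e$ is large, then the chart has size $D$.

The polynomials in $(z,u)$ of weighted degree at most $D$ form a space of dimension at least $c_nD^ne^{k-1}$. They have degree at most $e$ in $u$, so vanishing on one vertical variety imposes $O_{n,m}(e^{k-2})$ linear conditions. There are at most $mp^n$ vertical varieties. Hence for large $e$ there is a non-zero polynomial $G(z,u)$, with $\Vert G\Vert\leq D$, that vanishes on all of them. Its restriction to a lift $\tilde\ell\in\cX$ has degree at most $D$ and has at least $\eta p/2$ zeros. So $G$ vanishes on every member of $\cX$.

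Apply Proposition \ref{sepProp}(ii), and then apply (i) to each group. We obtain a separation of $\cX$ of size $2CD$. Each of its groups is contained in an algebraic set of dimension at most $n+k-2$ and degree at most $C$.

\medskip

\noindent{\bf Step 3: Lines are grouped with the vertical varieties that they meet.} For a vertical variety $X$, the polynomial $h_X$ has degree at most $2Ce$ in $v$. So $X\cap Z(h_X)$ has bounded degree and dimension at most $j-1$. By the induction hypothesis, there are only $o(p\#L)$ incidences for which $(y,v_\ell)$ lies in one of these sets. Thus for all but $o(\#L)$ of the kept lines, $\tilde\ell$ has at least $\eta p/3$ points that lie in $X\setminus Z(h_X)$ for some vertical $X$.

The polynomial $h_{\tilde\ell}$ has at most $2CD\leq\eta p/12$ zeros on $\tilde\ell$. At each of the remaining points, of which there are at least $\eta p/4$, the definition of a separation forces $\tilde\ell$ and $X$ to be in the same group.

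\medskip

\noindent{\bf Step 4: One group is large.} Let $E_i$ be the set of points $y$ over which the $i$-th group has a vertical member. Then $\sum_i\#E_i\leq mp^n$. By Step 3, a positive proportion of the lines of $L$ have at least $\eta p/4$ points in the set $E_i$ of their own group. By Lemma \ref{noSplitLem}, all but $o(\#L)$ of these lines belong to groups with $\#E_i\geq C_0^{-1}(\eta/4)^np^n$. There are boundedly many such groups, so one of them contains the lifts of a positive proportion of $L$.

These lifts lie in an algebraic set $V$ of bounded degree and dimension at most $n+k-2$. Distinct lines have disjoint lifts. Hence the lines of $Y$ whose lifts lie in $V$ form a closed set of bounded degree and dimension at most $n+k-3<\dim Y$. This contradicts \eqref{generic}.
\end{proof}

\section{Proof of Theorem \ref{mainThm}}\label{proofSec}

We now derive a contradiction from \eqref{biased}.

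\medskip

\noindent{\bf Step 1: Choosing the parameters.}\\
Let $h(j)$ be the dimension of the space of polynomials of degree at most $j$ on the generic fiber $C_z$. Put
\[
b(m)=\sum_{j<m}h(j)=\kappa m^k+O(m^{k-1}),\qquad\kappa>0 .
\]
We will fix a small number $\gamma>0$, depending on $\eps$ and $k$, and then a large integer $m$ with $m\gamma\eps/2\geq n+1$. Shrink $O$ so that the Hilbert function of each $C_y$, $y\in O$, agrees with $h$ up to degree $2m$. Discard the $o(\#L)$ lines that do not meet $O$.

Let $D=(m+n)p$. Let $\mathcal P$ be the space of polynomials on $\Aff^n$ of degree at most $D$, and let $\mathcal I\subset\mathcal P$ consist of those that vanish on every line of $L$. We estimate $H=\dim\mathcal P/\mathcal I$ in two ways.

For $P\in\mathcal P$, let $P_{y,j}$ be the homogeneous part of degree $j$ of $P(y+\cdot)$. Say that $P$ is \emph{flat to order $r$ at $y$} if $P_{y,j}(v,1)=0$ for all $j<r$ and all $v\in C_y$. For $y\in O$ and $r\leq2m$, this imposes $b(r)$ independent linear conditions on the Taylor expansion of $P$ at $y$. If $P$ is flat to order $r$ at $y$, then its restriction to any line of $Y$ through $y$ vanishes to order $r$ at $y$. We also note that if $P$ vanishes on a line through $y$ with direction $(v,1)$, then $P_{y,j}(v,1)=0$ for every $j$.

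\medskip

\noindent{\bf Step 2: An upper bound for $H$.}\\
For $y\in O(\FF_p)$, define
\[
m_y=\big\lceil m\big(1+\gamma(f(y)-\eps/2)\big)\big\rceil\leq2m .
\]
Each line of $L$ has $O(1)$ points outside $O$. By \eqref{biased},
\[
\sum_{y\in\ell\cap O(\FF_p)}m_y\geq pm(1+\gamma\eps/2)-O(1)>D\quad\textrm{for all}\ \ell\in L .
\]
So a polynomial in $\mathcal P$ that is flat to order $m_y$ at every $y\in O(\FF_p)$ belongs to $\mathcal I$. Since $f$ has mean zero,
\[
H\leq\sum_{y\in O(\FF_p)}b(m_y)
\leq p^nb(m)\Big(1-\frac{k\gamma\eps}{2}+O(\gamma^2)+O(m^{-1})+o(1)\Big).
\]
The implied constants here depend only on $k$ and $h$. We can therefore fix $\gamma$ and $m$ so that
\begin{equation}\label{upperBd}
H\leq(1-\gamma\eps/4)\,p^nb(m).
\end{equation}

\medskip

\noindent{\bf Step 3: Elements of $\mathcal I$ vanish on almost all lines of $Y$.}\\
Let $c=2^{-n}C_0^{-1}$ and $M=\lceil4(m+n)/c\rceil$. Let $E$ be the set of $y\in O(\FF_p)$ with the following property: every polynomial of degree less than $M$ that vanishes at the points $v_\ell$, for all $\ell\in L$ through $y$, vanishes on $C_y$.

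If $y\in O(\FF_p)\setminus E$, then these points $v_\ell$ lie in a proper closed subset of $C_y$ of bounded degree. By Proposition \ref{spreadProp}, all but $o(p\#L)$ incidences have $y\in E$. Hence all but $o(\#L)$ lines of $L$ contain at least $p/2$ points of $E$. Lemma \ref{noSplitLem}, applied to a single group, gives $\#E\geq cp^n$.

Call a line of $Y(\FF_p)$ \emph{good} if it contains at least $cp/2$ points of $E$. By Proposition \ref{mixProp}, all but $o(p^{n+k-2})$ of these lines are good.

Let $P\in\mathcal I$. By the definition of $E$, $P$ is flat to order $M$ at every point of $E$. On a good line it therefore has at least $Mcp/2>D$ zeros, counted with multiplicity. So $P$ vanishes on every good line.

\medskip

\noindent{\bf Step 4: A lower bound for $H$.}\\
For $y\in O(\FF_p)$, the variety $C_y$ has $(1+o(1))p^{k-1}$ rational points. By Step 3, for all but $o(p^n)$ such $y$, at least half of these points are directions of good lines through $y$. A polynomial of degree less than $m$ that does not vanish on $C_y$ has only $O(p^{k-2})$ rational zeros there. We conclude that there is a set $E'\subset O(\FF_p)$ of $(1-o(1))p^n$ points at which every $P\in\mathcal I$ is flat to order $m$.

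Let $\mathfrak m_y$ be the maximal ideal of $y$, and let $w_i=z_i^p-z_i$. The product of the ideals $\mathfrak m_y^m$ over $y\in\FF_p^n$ is $(w_1,\ldots,w_n)^m$. The quotient by this ideal is spanned by the products $z^\beta w^\alpha$ with all $\beta_i<p$ and $|\alpha|<m$. These have degree at most $D$. By the Chinese remainder theorem, the map
\[
\mathcal P\to\bigoplus_{y\in\FF_p^n}\kk[z]/\mathfrak m_y^m
\]
is onto. Thus the conditions of flatness to order $m$ at the points of $E'$ are linearly independent on $\mathcal P$. All of them hold on $\mathcal I$, so
\[
H\geq(\#E')\,b(m)=(1-o(1))\,p^nb(m).
\]
This contradicts \eqref{upperBd}, and Theorem \ref{mainThm} is proved.\qed

\section{The obstructions in three dimensions}

\begin{proof}[Proof of Theorem \ref{threeThm}]
Take a sequence of counterexamples with $C\to\infty$. An irreducible surface of bounded degree other than a plane carries a family of lines of dimension at most $1$. It therefore contains $O(p)=o(\#L/p)$ lines of $L$. Hence (W) holds in the asymptotic form used in Section \ref{familySec}, and we construct $Y$ as before. Since (S) was used only for Lemma \ref{fieldLem}(ii), it suffices to prove that statement from the present hypotheses.

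Suppose that $\Omega(t)$ contains an extension $K$ of $\bk(z)$ of finite degree $\Delta\geq2$. Let $\pi\colon X\to\PP^3$ be a morphism from a smooth projective variety with function field $K$. Let $H$ now denote the pullback of the hyperplane class. The general line $\ell\in Y$ lifts to a curve $\Gamma\subset X$ that maps isomorphically onto $\ell$. These lifts form a covering family of dimension $\dim Y\geq3$.

A general member of a covering family of rational curves in characteristic zero has normal bundle $\mathcal O(a)\oplus\mathcal O(b)$ with $a\geq b\geq0$, and its deformations are unobstructed \cite[Chapter II]{Kol}. The differential of $\pi$ embeds this sheaf into the normal bundle $\mathcal O(1)^2$ of $\ell$, so $a\leq1$. If $a=b=1$, then $\Gamma$ moves in a four-dimensional family and the general line of $\PP^3$ lifts to $X$. This is impossible, because the preimage of a general line is irreducible by Bertini's theorem. Since $a+b+2\geq\dim Y\geq3$, we conclude that
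\[
(a,b)=(1,0),\qquad\dim Y=3,\qquad K_X\cdot\Gamma=-3 .
\]

The image of the summand $\mathcal O(1)$ determines a plane $\Pi_\ell\supset\ell$. For general $x\in\Gamma$, the deformations of $\Gamma$ through $x$ project to a cone with vertex $\pi(x)$. A normal field that vanishes at $x$ lies in the summand $\mathcal O(1)$. So $\Pi_\ell$ is the tangent plane of this cone along $\ell$, whichever $x$ is chosen.

\medskip

\noindent{\bf Case (A): The cone is a plane.} Then it equals $\Pi_\ell$. Letting $x$ vary, we see that the general line of $\Pi_\ell$ belongs to $Y$. The planes with this property form a set of bounded degree, defined over $\FF_p$, which has dimension $1$ because $\dim Y=3$. The lines that lie in two such planes form a set of dimension at most $2$. By \eqref{generic}, all but $o(\#L)$ lines of $L$ lie in exactly one such plane, which must then be defined over $\FF_p$. There are $O(p)$ of these rational planes, and each contains $o(\#L/p)$ lines. This is a contradiction.

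\medskip

\noindent{\bf Case (B): The cone is not a plane.} Then a general plane through $\pi(x)$ contains two distinct lines of the cone. The preimage $S$ of this plane is a smooth irreducible surface, on which $H^2=\Delta$. It contains two distinct lifts $\Gamma_1,\Gamma_2$ through $x$. By adjunction, $K_S\cdot\Gamma_i=(K_X+H)\cdot\Gamma_i=-2$, and hence $\Gamma_i^2=0$. Also $\Gamma_1\cdot\Gamma_2\geq1$. The Hodge index theorem gives
\[
2\Delta\leq H^2\,(\Gamma_1+\Gamma_2)^2\leq\big(H\cdot(\Gamma_1+\Gamma_2)\big)^2=4 .
\]
So $\Delta=2$, equality holds, and $H$ is numerically equivalent to $\Gamma_1+\Gamma_2$ on $S$. Therefore $K_S\cdot H=-4$, and the preimage of a general line has genus $0$.

A double cover of a line by a curve of genus $0$ has two branch points. Thus $K$ is the function field of a double cover $w^2=Q$, where $Q$ is a quadratic form of rank at least $2$. The restriction of $Q$ to each line of $Y$ is a square. If $Q$ has rank $2$ or $3$, then the lines with this property through a general point lie in finitely many planes, contrary to the assumption of this case. So $Z(Q)$ is a smooth quadric, and every line of $Y$ is tangent to it or contained in it. This contradicts the hypothesis of the theorem.

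Hence Lemma \ref{fieldLem}(ii) holds, and the rest of the proof of Theorem \ref{mainThm} applies without change.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} B. Bukh and T.-W. Chao, \emph{Sharp density bounds on the finite field Kakeya problem}, Discrete Anal. (2021).

\bibitem{CY} T.-W. Chao and H.-H. H. Yu, \emph{Finite field Nikodym problem for spread line sets}, preprint, 2026.

\bibitem{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem{vdDS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).

\bibitem{D} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. 22 (2009).

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).

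\bibitem{EH} J. Ellenberg and M. Hablicsek, \emph{An incidence conjecture of Bourgain over fields of positive characteristic}, Forum Math. Sigma 4 (2016).

\bibitem{FO} K. F\"assler and T. Orponen, \emph{A note on Kakeya sets of horizontal and $SL(2)$ lines}, arXiv:2210.09955.

\bibitem{FL} W. Fulton and R. Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981.

\bibitem{GZ} L. Guth and J. Zahl, \emph{Polynomial Wolff axioms and Kakeya-type estimates in $\mathbb R^4$}, Proc. London Math. Soc. 117 (2018).

\bibitem{GZ2} L. Guth and J. Zahl, \emph{Algebraic curves, rich points, and doubly-ruled surfaces}, arXiv:1503.02173.

\bibitem{KWZ} N. H. Katz, S. Wu, and J. Zahl, \emph{Kakeya sets from lines in $SL_2$}, Ars Inven. Anal. (2023), Paper No. 6.

\bibitem{KZ} N. H. Katz and J. Zahl, \emph{An improved bound on the Hausdorff dimension of Besicovitch sets in $\mathbb R^3$}, J. Amer. Math. Soc. 32 (2019).

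\bibitem{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{K} J. Koll\'ar, \emph{Szemer\'edi--Trotter-type theorems in dimension 3}, Adv. Math. 271 (2015).

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka, and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954).

\bibitem{Le} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{LSW} B. Lund, S. Saraf, and C. Wolf, \emph{Finite field Kakeya and Nikodym sets in three dimensions}, SIAM J. Discrete Math. 32 (2018).

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions} and \emph{Every four-dimensional Kakeya set has full Hausdorff dimension}, preprints, github.com/openai/math, 2026.

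\bibitem{TaoReg} T. Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. 10 (2015).

\bibitem{TaoNik} T. Tao, \emph{New Nikodym set constructions over finite fields}, preprint, 2025.

\bibitem{W} M. N. Walsh, \emph{Concentration estimates for algebraic intersections}, arXiv:1906.05843.

\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{Z} J. Zahl, \emph{A survey of the Kakeya conjecture, 2000--2025}, arXiv:2512.09397.

\end{thebibliography}

\end{document}
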